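# On the total curvature of shortest paths among convex obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A shortest path that avoids $k$ convex obstacles in $\mathbb R^n$ has total curvature bounded in terms of $n$ and $k$. The obstacles may overlap and touch in any way. The same holds in normed spaces, with a bound that also depends on the ellipticity of the norm.

## 1. Introduction

Lebedeva and Petrunin [7] proved that minimizing geodesics on convex surfaces in $\mathbb R^3$ have uniformly bounded total curvature, and asked whether this remains true in higher dimensions. Such a geodesic is a shortest way around one convex obstacle. We prove a bound for any number of obstacles, in any dimension, and for non-Euclidean norms as well.

Let $\Lambda\ge1$. A $C^1$ function $L\colon\mathbb R^n\to\mathbb R$ is called *$\Lambda$-elliptic* if $\nabla L$ is $\Lambda$-Lipschitz and
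$$\langle\nabla L(v)-\nabla L(w),v-w\rangle\ge \Lambda^{-1}|v-w|^2$$
for all $v,w$. A norm is $\Lambda$-elliptic if $L(v)=\frac12\|v\|^2$ is. The Euclidean norm is $1$-elliptic, and every Minkowski norm in the sense of Finsler geometry is $\Lambda$-elliptic for some $\Lambda$.

**1.1. Main theorem.** *For any $n$, $k$ and $\Lambda$ there is a constant $C$ with the following property. Let $K_1,\dots,K_k$ be open convex sets in $\mathbb R^n$, and let $\gamma$ be a shortest path in $\mathbb R^n\setminus(K_1\cup\dots\cup K_k)$ with respect to a $\Lambda$-elliptic norm. Then the total curvature of $\gamma$ is at most $C$.*

Nothing is assumed about the smoothness, size or mutual position of the obstacles. Overlaps are the main difficulty. The path may pass from one obstacle to another arbitrarily many times, and it may follow creases and gaps with arbitrarily small angles. We know of no earlier proof that its total curvature is even finite. The constant comes from a compactness argument and is not explicit.

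**1.2. Corollary.** *For a $\Lambda$-elliptic norm on $\mathbb R^n$, the total curvature of a minimizing geodesic on a convex hypersurface is bounded in terms of $n$ and $\Lambda$.*

The Euclidean case of this corollary is the question of [7].

**1.3. Corollary.** *Let $N$ convex bodies with masses $m_i$ move in $\mathbb R^d$ by translations $x_i(t)$, keeping their interiors disjoint. Suppose that the motion minimizes $\int_0^1\sum m_i|\dot x_i|^2dt$ for the given initial and final positions. Then the total curvature of the curve $(\sqrt{m_1}\,x_1,\dots,\sqrt{m_N}\,x_N)$ is bounded in terms of $N$ and $d$, independently of the shapes and masses.*

The following results are the closest to ours.

- Liberman [8] bounded the total curvature of short geodesics on a convex surface using the diameter and the inradius. Usov [13] found the sharp bound on graphs of Lipschitz convex functions. Lemma 3.3 is a variant of Liberman's monotonicity.
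- A universal bound in $\mathbb R^3$ was asked for in [1], [11] and [2], and obtained in [7]. Bárány, Kuperberg and Zamfirescu [2] showed that a minimizing geodesic can wind around a line any number of times.
- Burago, Ferleger and Kononenko [4] bounded the number of collisions of a billiard trajectory with finitely many convex walls, locally and under a non-degeneracy condition on the walls. For hard balls their bound depends on the masses and radii. The main theorem is a counterpart for shortest paths, in which no such condition is needed.
- De Berg, Matoušek and Schwarzkopf [3] proved that two points connected outside $k$ convex obstacles are connected by a polygonal line whose number of edges is bounded in terms of $k$ and $n$. Lemma 4.2 is a version of this fact for paths that go forward in time with bounded speed.
- Burago and Ivanov [5] studied geodesics on surfaces in normed spaces. They showed that a complete strictly convex surface in a three-dimensional space with a smooth strictly convex norm contains no geodesic line.

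**Idea of the proof.** We treat the path as the motion of a particle, and show that the total variation of its velocity is at most a constant times the oscillation. At each moment the particle is attracted to the intersection of the obstacles that it touches. We call the list of these obstacles the *color* of the moment. The angles between the obstacles never enter the estimates.

Global minimality is used only once. It shows that, seen from any point of the path, the motion is almost radial at all but boundedly many scales. This kind of count is borrowed from the theory of minimal surfaces; compare [6]. In the radial regime the velocity is pushed around by nested convex sets, much like a curve of steepest descent in [10]. This limits the number of large turns.

To add up the small turns, we use induction on the set of colored normals that occur along the path. If an arc misses some of them, then the estimate holds by induction. Between two small arcs that see all of them, a fixed linear function of the velocity drops by an amount comparable to the oscillation. These drops telescope.

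## 2. Preliminaries

**Total curvature.** The total curvature $\operatorname{tc}\gamma$ is the supremum of the sums of Euclidean exterior angles of polygonal lines inscribed in $\gamma$. It equals the variation of the unit tangent vector in the sphere [12]. So, if $|\dot\gamma|\ge a>0$ and $\dot\gamma$ agrees almost everywhere with a function of total variation $V$, then
$$\operatorname{tc}\gamma\le\pi V/a.\tag{2.1}$$

**Elliptic functions.** For a $\Lambda$-elliptic $L$, set
$$D(w,v)=L(w)-L(v)-\langle\nabla L(v),w-v\rangle .$$
Then
$$\tfrac1{2\Lambda}|w-v|^2\le D(w,v)\le\tfrac\Lambda2|w-v|^2.\tag{2.2}$$
In particular, a $\Lambda$-elliptic norm is strictly convex and is within a factor $\sqrt\Lambda$ of the Euclidean norm. Also, if curves $x$ and $y$ have the same domain and the same ends, and $\int L(\dot y)\le\int L(\dot x)$, then for any vector $w$
$$\int|\dot y-w|^2\le\Lambda^2\int|\dot x-w|^2.\tag{2.3}$$

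**Nerves.** Given sets $A_1,\dots,A_m$, put $A_S=\bigcap_{i\in S}A_i$; for $S=\varnothing$ this is the whole space. Two families *have the same nerve* if $A_S$ and $B_S$ are empty for the same $S$. The next two lemmas are standard.

**2.1. Lemma.** *Let $A_1,\dots,A_m$ be nonempty open convex sets in $\mathbb R^d$ that miss the points $q$ and $q'$. Then there is a family $B_i\supset A_i$ with the same nerve that misses $q$ and $q'$, in which each $B_i$ is an intersection of at most $2^m+2$ open half-spaces.*

*Proof.* Suppose $A_S=\varnothing$. For each $i\in S$ in turn, enlarge $A_i$ to an open half-space disjoint from the intersection of the other current sets with indices in $S$. If that intersection is empty, use the whole space. We get sets $H_{S,i}\supset A_i$ with empty intersection. Let $B_i$ be the intersection of all the $H_{S,i}$ and of two open half-spaces that contain $A_i$ and miss $q$ and $q'$ respectively. ∎

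**2.2. Lemma.** *Let $A_i\subset B_i$ be finite families of open convex sets in $\mathbb R^d$ with the same nerve. If two points outside $\bigcup B_i$ are joined by a path outside $\bigcup A_i$, then they lie in one connected component of $Y=(\mathbb R^d\cup\{\infty\})\setminus\bigcup B_i$.*

*Proof.* By the Mayer–Vietoris sequence and induction on the number of sets, the inclusion $\bigcup A_i\subset\bigcup B_i$ induces an isomorphism in homology. By Alexander duality in zeroth Čech cohomology, every locally constant integer function on $Y$ extends to such a function on the complement of $\bigcup A_i$. Therefore it takes equal values at our two points. Since $Y$ is compact, the statement follows. ∎

## 3. Trajectories

Until Section 8 we fix $n$, $k$ and $\Lambda$; all constants may depend on them. We will need moving frames, so we allow obstacles in space-time $\mathbb R\times\mathbb R^n$. A Lipschitz curve is *free* if its graph misses the obstacles.

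Let $\mathcal M=\{1,\dots,2^k\}\times\mathbb S^{n-1}$. Its elements $(c,\nu)$ are called *marks*, and $c$ is the *color* of the mark. The distance between marks is $|\nu-\nu'|$ if their colors agree, and $3$ otherwise.

**3.1. Definition.** A *trajectory* is a $C^1$ curve $y\colon J\to\mathbb R^n$ on a compact interval, with velocity $v=\dot y$ of bounded variation. It comes with a $\Lambda$-elliptic function $L$, with $k$ open convex obstacles in space-time, and with a set of *marked* moments $t$, each carrying a mark $(c(t),\nu(t))$. The following is required.

- **(a)** The curve $y$ is free and minimizes $\int L(\dot y)\,dt$ among free curves with the same ends.
- **(b)** Let $p=\nabla L(v)$, and let $\kappa$ be the measure $|dp|$. Then $\kappa$-almost all moments are marked, and $dp=-\nu\,d\kappa$.
- **(c)** If $s<t$ are marked moments of the same color and $\bar v=\frac{y(t)-y(s)}{t-s}$, then
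$$\langle\nu(s),\bar v-v(s)\rangle\le0\qquad\text{and}\qquad\langle\nu(t),v(t)-\bar v\rangle\le0 .$$

For an interval $I\subset J$, denote by $\operatorname{osc}I$ the diameter of $v(I)$, and by $\operatorname{var}I$ the total variation of $v$ on $I$. Ellipticity gives $\Lambda^{-1}\operatorname{var}I\le\kappa(I)\le\Lambda\operatorname{var}I$. By (b), for any $C^1$ curve $w(t)$ we have
$$dD(w,v)=\langle\nabla L(w)-\nabla L(v),dw\rangle+\langle\nu,w-v\rangle\,d\kappa.\tag{3.1}$$

The class of trajectories is closed under restriction to subintervals and under shifts and reversal of time. For reversal, replace $L(\xi)$ by $L(-\xi)$. The class is also closed under the changes $y\mapsto(y-x_0-tw)/a$ with $a>0$; here we replace $L(\xi)$ by $a^{-2}L(w+a\xi)$. The marks are not affected.

The main theorem will follow from the next statement, whose proof ends in Section 7.

**3.2. Key theorem.** *There is a constant $C$ such that $\operatorname{var}J\le C\operatorname{osc}J$ for every trajectory $y\colon J\to\mathbb R^n$.*

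**3.3. Lemma.** *Let $s<t$ be marked moments of the same color. If $\nu(s)$ and $\nu(t)$ are within $\eta$ of a vector $\theta$, then*
$$\langle\theta,v(t)-v(s)\rangle\le2\eta\operatorname{osc}[s,t].$$

*Proof.* Replace the normals in (c) by $\theta$ and add the two inequalities. The error is at most $2\eta\operatorname{osc}[s,t]$, since $\bar v$ lies in the convex hull of $v([s,t])$. ∎

**3.4. Proposition.** *Let $f_1,\dots,f_k$ be smooth convex functions on $\mathbb R^n$. Assume that for each $S$ the system $f_i<0$, $i\in S$, has a solution whenever the system $f_i\le0$, $i\in S$, has one. Suppose that $y$ minimizes $\int_0^1L(\dot y)$ among $H^1$ curves with given ends in $\bigcap\{f_i\ge0\}$, and all $f_i$ are positive at the ends. Then $y$ is a trajectory with the obstacles $\mathbb R\times\{f_i<0\}$.*

*Proof.* Consider the affine constraints
$$f_i(y(t))+\langle\nabla f_i(y(t)),x(t)-y(t)\rangle\ge0$$
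on a curve $x$. By convexity they imply $f_i(x)\ge0$. So $y$ is a minimizer under these constraints.

Let $S(t)=\{i:f_i(y(t))=0\}$, and choose a point $x_S$ at which $f_i<0$ for all $i\in S=S(t)$. Then $\langle\nabla f_i(y(t)),y(t)-x_S\rangle>0$ for $i\in S$. A partition of unity now gives a variation of $y$ with fixed ends that satisfies all the constraints strictly.

The Kuhn–Tucker theorem for convex problems with a strictly feasible point [9, §8.3] provides finite nonnegative measures $\kappa_i$, supported on $\{f_i(y)=0\}$, such that
$$dp=-\sum_i\nabla f_i(y)\,d\kappa_i .$$
So $p$ and $v$ have bounded variation.

If $i\in S(t)$, then the one-sided velocities at $t$ satisfy $\langle\nabla f_i,v^+\rangle\ge0\ge\langle\nabla f_i,v^-\rangle$. Hence $\langle p^+-p^-,v^+-v^-\rangle\le0$. Thus $v$ is continuous, and $\langle\nabla f_i,v(t)\rangle=0$ for $i\in S(t)$.

For $\kappa$-almost all $t$, the unit vector $\nu(t)=-dp/d\kappa$ is a nonnegative combination of the vectors $\nabla f_i(y(t))$ with $i\in S(t)$. Mark these moments, taking $S(t)$ as the color. Then $\langle\nu(t),v(t)\rangle=0$. If $S(s)=S(t)$, then convexity gives $\langle\nu(t),y(s)-y(t)\rangle\le0$. Condition (c) follows. ∎

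## 4. Tubes

**4.1. Pushing lemma.** *Let $A_1,\dots,A_m$ be open convex sets in space-time, $J$ a compact interval, $t_*\notin J$, and $Z\subset\mathbb R^n$ a nonempty compact convex set. Assume that each $A_S$ that meets $J\times\mathbb R^n$ also meets $\{t_*\}\times Z$.*

*Let $t_1$ be the end of $J$ nearest to $t_*$, and let $(t_1,x_1)\notin\bigcup A_i$. Then there is a Lipschitz curve $x\colon J\to\mathbb R^n$ with $x(t_1)=x_1$ whose graph misses all $A_i$, and such that almost everywhere*
$$x-(t-t_*)\,\dot x\in Z .$$

*Proof.* We may assume that $t_*<t_1$. For each $A_S$ that meets $J\times\mathbb R^n$, choose $z_S\in A_S\cap(\{t_*\}\times Z)$. Choose compact convex sets $A_i'\subset A_i$ containing all $z_S$ with $i\in S$.

The open sets $A_S\setminus\bigcup_{i\notin S}A_i'$, for these $S$, cover $J\times\mathbb R^n$. Take a subordinate smooth partition of unity $\varphi_S$ and set $z(q)=\sum\varphi_S(q)z_S$. Then $z(q)\in\{t_*\}\times Z$, and $z(q)\in A_i'$ whenever $q$ is near $A_i'$.

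Let $q(t)=(t,x(t))$ solve
$$\dot q=\frac{q-z(q)}{t-t_*},\qquad q(t_1)=(t_1,x_1).$$
Near $A_i'$, the point $q$ moves directly away from a point of $A_i'$. So its distance to $A_i'$ does not decrease there, and it never reaches $A_i'$.

Now let the sets $A_i'$ exhaust $A_i$. The resulting curves are uniformly Lipschitz, and any partial limit has the required properties. ∎

For $Z\subset\mathbb R^n$, write $\hat Z=\{(t,x):t>0,\ x/t\in Z\}$. Let $Q$ be a closed cube, and let $Q^+$ be the open concentric cube twice as large. The set $Q^+\setminus Q$ is a union of $2n$ open boxes; the cones over them will be called *walls*.

Given the obstacles $K_1,\dots,K_k$ in space-time, denote by $\mathcal A(Q)$ the family formed by the sets $K_i\cap\hat Q^+$ and the walls. A path in $\{t>0\}$ that starts in $\hat Q$ and misses $\mathcal A(Q)$ stays in $\hat Q$ and misses the obstacles.

Project each nonempty intersection of members of $\mathcal A(Q)$ to the time axis. The ends of the resulting intervals are the *critical moments* of $Q$. There are at most $2^{k+2n+1}$ of them. If an open interval $I$ contains no critical moment, then each intersection meets either all the slices $\{t\}\times\mathbb R^n$ with $t\in I$, or none of them.

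We will apply the pushing lemma with $Z=t_*\overline{Q^+}$, to graphs in $\hat Q$ on which $0<t_*\le3|t-t_*|$. In this case $\dot x-\frac xt=\frac{t_*}{t-t_*}(\frac xt-\zeta)$ for some $\zeta\in\overline{Q^+}$. Therefore
$$|\dot x-x/t|\le3\operatorname{diam}Q^+.\tag{4.1}$$

**4.2. Connecting lemma.** *Let $Q=[-1,1]^n$ and $0<2h\le r$. Suppose that $I=(h/4,4r)$ contains no critical moment of $Q$. Let $q$ and $q'$ be points at the times $h$ and $2h$, joined by some path in $\hat Q\cap\{h\le t\le r\}$ that misses the obstacles. Then they are joined by the graph of a free curve with speed at most a constant $V=V(n,k)$.*

*Proof.* Let $A_1,\dots,A_m$ be the nonempty intersections of the members of $\mathcal A(Q)$ with $I\times\mathbb R^n$. Let $B_i\supset A_i$ be provided by Lemma 2.1 for the points $q$ and $q'$. If $B_S\ne\varnothing$, then $A_S\ne\varnothing$. So $B_S$ meets $\{t\}\times tQ^+$ for every $t\in I$.

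The part of $\hat Q\cap\{h\le t\le2h\}$ outside $\bigcup B_i$ is a union of at most $N=(2^m+2)^m$ compact convex sets $R_j$. Each of them is obtained by removing one defining half-space of every $B_i$. Choose an interval $[\alpha,\beta]\subset(h,2h)$ of length $h/(4N^2)$ that contains no end of the time projection of any $R_j\cap R_{j'}$.

Apply the pushing lemma to the sets $B_i$ twice. Push $q$ forward to a point $q_\alpha$ at time $\alpha$, using $t_*=h/2$. Push $q'$ backward to a point $q_\beta$ at time $\beta$, using $t_*=3h$. Both graphs stay in $\hat Q$, and by (4.1) the speeds are bounded in terms of $n$.

Add the half-spaces $\{t<h\}$ and $\{t>r\}$ to the family $A_i$. Add $\{t<\alpha\}$ and $\{t>\beta\}$ to the family $B_i$. The enlarged families have the same nerve, and $q_\alpha$ is joined to $q_\beta$ outside the first one. By Lemma 2.2, these points lie in one component of the complement $Y$ of the second one. Because of the walls, $Y\cap\hat Q$ is open and closed in $Y$.

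Hence there is a chain of at most $N$ sets $R_j$ from $q_\alpha$ to $q_\beta$, in which consecutive sets intersect at some time in $[\alpha,\beta]$. By the choice of $[\alpha,\beta]$, they intersect at every such time. Pick points in the consecutive intersections at equally spaced times, and join them by segments. This connects $q_\alpha$ to $q_\beta$ with speed at most $16\sqrt n\,N^3$. ∎

## 5. Almost radial moments

By a *dyadic interval* we mean an interval $[2^j,2^{j+1})$ with $j\in\mathbb Z$.

**5.1. Radial lemma.** *For any $\tau>0$ there is $N$ such that the following holds. Let $y\colon[0,T]\to\mathbb R^n$ be a trajectory with $y(0)=0$ and $|v|\le1$. Set $u(t)=y(t)/t$. Then all but at most $N$ dyadic intervals in $[0,T]$ contain a moment at which $|v-u|\le\tau$.*

*Proof.* Subdivide $Q_0=[-1,1]^n$ into equal cubes with a small side $\eta\le\frac12$. Consider a dyadic interval $[r/2,r)\subset[0,T]$, and put $h=\eta^2r$. Discard it if $(h/4,4r)$ contains a critical moment of $Q_0$ or of one of the small cubes. The number of discarded intervals is bounded in terms of $\eta$.

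For a remaining interval, let $Q$ be a small cube containing $u(r)$. Apply the pushing lemma to $\mathcal A(Q)$ with $t_*=2r$. We get a free curve $x\colon[2h,r]\to\mathbb R^n$ with $x(r)=y(r)$ and with graph in $\hat Q$. By (4.1), $|\dot x-u(r)|\le8\sqrt n\,\eta$.

The points $(h,y(h))$ and $(2h,x(2h))$ are joined by the graphs of $y$ and $x$. By the connecting lemma, $x$ extends to a free curve on $[0,r]$ that equals $y$ on $[0,h]$ and has speed at most $V$ on $[h,2h]$. From (a) and (2.3) we get
$$\int_0^r|v-u(r)|^2dt\le C\eta^2r,$$
where $C$ does not depend on $\eta$.

So $|v(t)-u(r)|\le\sqrt{2C}\,\eta$ for some $t\in[r/2,r)$. Since $u(t)$ is the average of $v$ over $[0,t]$, we also have $|u(t)-u(r)|\le\sqrt{2C}\,\eta$. It remains to take $\eta$ small. ∎

## 6. Large turns

**6.1. Sliding lemma.** *For any $\varepsilon,C>0$ there is $\eta>0$ such that no trajectory has $\operatorname{osc}J\ge\varepsilon$, $\operatorname{var}J\le C$ and*
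$$\langle\nu(s),v(t)-v(s)\rangle\le\eta$$
*for all marked moments $s,t$ of the same color.*

*Proof.* Assume there is a sequence of such trajectories with $\eta\to0$. On each of them use the parameter $\sigma\in[0,1]$ proportional to the measure $\kappa$. Then $v$ and $p$ are uniformly Lipschitz functions of $\sigma$.

Subtract their initial values and pass to a subsequence. We may assume that $v$ and $p$ converge uniformly to $v_\infty$ and $p_\infty$. We may also assume that the closures of the sets of marked triples $(\sigma,c,\nu)$ converge to a compact set $\Omega$ in the Hausdorff sense. Note that $v_\infty$ is not constant.

Let $E_c$ be the set of parameters that occur in $\Omega$ with color $c$. If $(\sigma,c,\nu)\in\Omega$, then the restriction of $\langle\nu,v_\infty\rangle$ to $E_c$ attains its maximum at $\sigma$.

For almost every $\sigma$, both $v_\infty$ and $p_\infty$ are differentiable at $\sigma$, and $\sigma$ is a two-sided limit point of every $E_c$ that contains it. Fix such a $\sigma$ and put $\xi=v_\infty'(\sigma)$. Then $\langle\nu,\xi\rangle=0$ for all $(\sigma,c,\nu)\in\Omega$.

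By compactness, $\langle\nu,\xi\rangle$ is arbitrarily small at the marked moments with parameter close to $\sigma$, on all late terms of the sequence. Integrating (b) and passing to the limit, we get $\langle p_\infty'(\sigma),\xi\rangle=0$. On the other hand, ellipticity gives $\langle p_\infty'(\sigma),\xi\rangle\ge|\xi|^2/\Lambda$. Thus $v_\infty'=0$ almost everywhere, a contradiction. ∎

**6.2. Proposition.** *For any $\varepsilon,C>0$ there is $M=M(\varepsilon,C)$ such that the following holds. Suppose that a trajectory has $\operatorname{osc}J\le1$, and $\operatorname{var}I\le C$ for every interval $I\subset J$ with $\operatorname{osc}I\le\varepsilon$. Then $\operatorname{var}J\le M$.*

*Proof.* We may assume that $|v|\le1$. Divide $J$ into intervals of oscillation exactly $\varepsilon$ and a remainder of smaller oscillation. It suffices to bound the number $m$ of division points. Fix a small $\tau>0$, and suppose that $m$ is huge compared to $1/\tau$.

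*Choice of the origin.* Bisect the smallest interval containing the division points, and keep a half with at least half of them. Repeat until a single point $t_0$ remains. This takes at least $\log_2m$ steps. At every step the diameter of the current set is at least halved, and some point of that set is at least half of the diameter away from $t_0$.

So the distances from $t_0$ to the division points meet at least $\frac12\log_2m$ dyadic intervals. Shift, and reverse time if necessary. We may then assume that $t_0=0$, $y(0)=0$, and that the positive division points meet at least $\frac14\log_2m$ dyadic intervals. Call these intervals *occupied*, and set $u=y/t$.

*Choice of two blocks.* By the radial lemma, all but boundedly many occupied intervals contain a moment $r$ with $|v(r)-u(r)|\le\tau$. Unless it is one of the last two occupied intervals, there is a *block* $B=[r,r']$ with $\operatorname{osc}B=\varepsilon$ that ends within the next two occupied intervals or earlier.

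Keeping a sparse subsequence, we get arbitrarily many blocks $[r_j,r_j']$ with $r_j'\le\tau r_{j+1}$. To each block assign the set of pairs $(c(t),u(t))$ over its marked moments. Since $|u|\le1$, the pigeonhole principle gives a block $B$ and a later block $B'$ with the following property. For every marked $t\in B$ there is a marked $t'\in B'$ of the same color with $|u(t')-u(t)|\le\tau$.

*The first block slides.* Let $s,t\in B$ be marked moments of the same color, and let $t'$ be as above. Since $s\le\tau t'$,
$$\left|\frac{y(t')-y(s)}{t'-s}-u(t')\right|=\frac{s\,|u(t')-u(s)|}{t'-s}\le4\tau .$$
Condition (c) for $s$ and $t'$ gives
$$\langle\nu(s),u(t)-v(s)\rangle\le5\tau.\tag{6.1}$$

Apply (3.1) with $w=u$. Its first term is nonpositive, since $\dot u=(v-u)/t$. By (6.1) with $t=s$, its second term is at most $5\tau\,d\kappa$. Therefore on $B$
$$D(u,v)\le\tfrac\Lambda2\tau^2+5\tau\Lambda C .$$
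So $|u-v|=O(\sqrt\tau)$ on $B$, and (6.1) yields $\langle\nu(s),v(t)-v(s)\rangle\le O(\sqrt\tau)$. If $\tau$ is small in terms of $\varepsilon$ and $C$, this contradicts the sliding lemma. ∎

## 7. Full intervals

Call a closed set $X\subset\mathcal M$ *tame* if there are an open set $O\supset X$ and a constant $C$ such that $\operatorname{var}J\le C\operatorname{osc}J$ for every trajectory with all marks in $O$. The empty set is tame, since a trajectory without marks has constant velocity. The key theorem says that $\mathcal M$ is tame. In this section we assume the contrary.

If the intersection of a chain of closed sets is tame, then by compactness some member of the chain is tame. By Zorn's lemma there is a minimal closed set $X$ that is not tame. Fix this set; it is nonempty.

A trajectory is *$\rho$-close* if all its marks lie in the open $\rho$-neighborhood of $X$. An interval is *$\delta$-full* if every point of $X$ is at distance less than $\delta$ from the mark of some moment in that interval.

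**7.1. Claim.** *For any $\delta>0$ there are $\rho_\delta>0$ and $C_\delta$ such that, on a $\rho_\delta$-close trajectory, every interval $I$ that is not $\delta$-full satisfies $\operatorname{var}I\le C_\delta\operatorname{osc}I$.*

*Proof.* Cover $X$ by finitely many open balls $U_i$ of radius $\delta/2$ centered in $X$. By minimality, each $X\setminus U_i$ is tame; let $O_i$ be its neighborhood from the definition. Choose $\rho_\delta$ so that the $\rho_\delta$-neighborhood of $X$ lies in every $O_i\cup U_i$. If $I$ is not $\delta$-full, then its marks miss some $U_i$, so they lie in $O_i$. ∎

Among the vectors that occur in $X$, choose a basis $\theta_1,\dots,\theta_d$ of their linear span. Let $\Pi$ be the orthogonal projection to this span, and put $f=\theta_1+\dots+\theta_d$.

Let $\Delta v$ and $\Delta p$ be the increments between two moments of an interval $G$ on a $\rho$-close trajectory. By (b), $|\Delta p-\Pi\Delta p|\le\rho\Lambda\operatorname{var}G$. Hence
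$$\Lambda^{-1}|\Delta v|^2\le\langle\Delta p,\Delta v\rangle\le\Lambda|\Delta v|\,\bigl(|\Pi\Delta v|+\rho\operatorname{var}G\bigr).$$
So there is a constant $b>0$, depending on $X$, such that
$$b\,|\Delta v|\le\max_i|\langle\theta_i,\Delta v\rangle|+\rho\operatorname{var}G.\tag{7.1}$$

**7.2. Excursion lemma.** *There is $\tau\in(0,1)$ such that the following holds for all sufficiently small $\rho$. Let $G$ be an interval on a $\rho$-close trajectory. Suppose that it begins with a $\tau$-full interval $I$ and ends with a $\tau$-full interval $I'$ disjoint from $I$. Then for any $w\in v(I)$ and $w'\in v(I')$,*
$$\tau\operatorname{osc}G\le\langle f,w-w'\rangle+\tfrac{n+1}{\tau}\bigl(\operatorname{osc}I+\operatorname{osc}I'+\rho\operatorname{var}G\bigr).$$

*Proof.* Set $\lambda=1/(4\Lambda)$ and $\delta=b\lambda/8$. Let $M_0=M(\delta,C_\delta)$ be provided by Proposition 6.2. These numbers are fixed before $\tau$, and so are the constants in $O(\tau)$ below. Assume $\rho\le\min\{\tau,\rho_\delta\}$.

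Rescale so that $\operatorname{osc}G=1$; then $\langle f,w-w'\rangle\ge-n$. If the inequality fails, then
$$\operatorname{osc}I+\operatorname{osc}I'+\rho\operatorname{var}G<\tau\qquad\text{and}\qquad\langle f,w-w'\rangle<\tau .$$

Apply Lemma 3.3 to moments of $I$ and $I'$ whose marks are near a point of $X$ with vector $\theta_i$. We get $\langle\theta_i,w-w'\rangle\ge-O(\tau)$ for each $i$. The sum of these numbers is less than $\tau$, so each of them is $O(\tau)$. By (7.1), $|w-w'|=O(\tau)$.

Let $t$ be a marked moment between $I$ and $I'$. Both $I$ and $I'$ contain marks within $2\tau$ of the mark of $t$. Lemma 3.3 gives $\langle\nu(t),v(t)-w\rangle\le O(\tau)$ and $\langle\nu(t),w'-v(t)\rangle\le O(\tau)$. Thus
$$|\langle\nu(t),v(t)-w\rangle|=O(\tau).\tag{7.2}$$

We have $|v-w|=O(\tau)$ on $I\cup I'$, while $|v-w|\ge\frac12$ somewhere on $G$. So for small $\tau$ there is an interval $H$ between $I$ and $I'$ on which $|v-w|\ge\lambda$, with $|v-w|=\lambda$ at its beginning and $|v-w|=\frac12$ at its end. By (2.2), the value $D(w,v)$ increases along $H$ by at least $\frac1{8\Lambda}-\frac1{32\Lambda}$. By (3.1) with constant $w$, and by (7.2),
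$$\tfrac3{32\Lambda}\le O(\tau)\cdot\operatorname{var}H.\tag{7.3}$$

It remains to bound $\operatorname{var}H$ independently of $\tau$. Let $H'\subset H$ be an interval with $\operatorname{osc}H'\le\delta$. By (7.1), at one of its moments
$$|\langle\theta_i,v-w\rangle|\ge b\lambda-\tau\ge4\delta$$
for some $i$. Hence $|\langle\nu,v-w\rangle|\ge2\delta$ throughout $H'$, for every vector $\nu$ within $\delta$ of $\theta_i$. For small $\tau$, by (7.2), no such vector occurs in a mark on $H'$. So $H'$ is not $\delta$-full, and $\operatorname{var}H'\le C_\delta$.

Proposition 6.2 now gives $\operatorname{var}H\le M_0$. For small $\tau$ this contradicts (7.3). ∎

*Proof of the key theorem.* Take $\tau$ from the excursion lemma, and set
$$K=\tfrac{n+1}\tau,\qquad\varepsilon=\tfrac\tau{8K},\qquad M=M(\varepsilon,C_\tau).$$
Choose $\rho\le\rho_\tau$ so small that the excursion lemma applies and $24K(M+1)\rho\le\tau$. Consider a $\rho$-close trajectory defined on $J$.

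By Proposition 6.2 and rescaling, any interval $J'\subset J$ with $\operatorname{var}J'>M\operatorname{osc}J'$ contains an interval $I$ such that
$$\operatorname{osc}I\le\varepsilon\operatorname{osc}J'\qquad\text{and}\qquad\operatorname{var}I>C_\tau\operatorname{osc}J' .$$
By Claim 7.1, this interval $I$ is $\tau$-full.

Divide $J$ into finitely many cells whose oscillations add up to at least $\frac12\operatorname{var}J$. Going from left to right, group the cells into intervals $J_1,\dots,J_m$. Close a group as soon as the sum of the oscillations of its cells exceeds $M$ times the oscillation of the group; the last group takes what is left. In every group this sum is at most $(M+1)\operatorname{osc}J_j$. Hence
$$\operatorname{var}J\le2(M+1)\Sigma,\qquad\text{where}\quad\Sigma=\sum_j\operatorname{osc}J_j.\tag{7.4}$$

For $j<m$ we have $\operatorname{var}J_j>M\operatorname{osc}J_j$. So $J_j$ contains a $\tau$-full interval $I_j$ with $\operatorname{osc}I_j\le\varepsilon\operatorname{osc}J_j$. Choose $w_j\in v(I_j)$.

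For $2\le j\le m-2$, apply the excursion lemma to $I_{j-1}$ and $I_{j+1}$. The interval that they span contains $J_j$ and lies in $J_{j-1}\cup J_j\cup J_{j+1}$. Add the resulting inequalities. The terms $\langle f,w_{j-1}-w_{j+1}\rangle$ telescope, and we get
$$\tau(\Sigma-3\operatorname{osc}J)\le2n\operatorname{osc}J+K(2\varepsilon\Sigma+3\rho\operatorname{var}J)\le2n\operatorname{osc}J+\tfrac\tau2\Sigma .$$
Together with (7.4), this bounds $\operatorname{var}J$ by a constant times $\operatorname{osc}J$. So $X$ is tame, a contradiction. ∎

## 8. Assembling the proof

Fix a $\Lambda$-elliptic norm and open convex obstacles $K_1,\dots,K_k\subset\mathbb R^n$. For a curve defined on $[0,1]$, put $E(y)=\frac12\int_0^1\|\dot y\|^2dt$. The free curves that minimize $E$ for given ends are the shortest paths parametrized with constant speed.

First we find one shortest path with bounded variation of velocity. Then we show that every shortest path is a limit of such paths for slightly different problems.

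**8.1. Claim.** *If two points are joined by a free path of length at most $2$, then they are joined by a minimizer of $E$ whose velocity has total variation at most $C(n,k,\Lambda)$.*

*Proof.* Exhaust each nonempty $K_i$ by sets $\{f_i<0\}$, where $f_i$ is smooth and convex and $\{f_i\le0\}\subset K_i$. After adding a small generic positive constant to all the $f_i$, Proposition 3.4 applies.

The minimizers for these smaller obstacles are therefore trajectories. Their speed is constant and at most $2$. By the key theorem, their velocities have uniformly bounded variation. A partial limit is a minimizer for the original obstacles, and the bound passes to the limit. ∎

*Proof of the main theorem.* After rescaling, $\gamma\colon[0,1]\to\mathbb R^n$ has $\|\dot\gamma\|=1$ almost everywhere. Fix $\eta>0$. Choose a smooth $G\colon[0,1]\to\mathbb R^n$ that is constant near each end and is $\eta$-close to $\nabla L(\dot\gamma)$ in $L^2$. Extend $g=\dot G$ by zero to $\mathbb R/2\pi\mathbb Z$, and set $e(t)=(\cos t,\sin t)$.

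Equip $\mathbb R^n\times\mathbb R^2$ with the $\Lambda$-elliptic norm $\sqrt{\|x\|^2+|\omega|^2}$. For small $\mu>0$, consider the obstacles $K_i\times\mathbb R^2$ and one more open convex obstacle
$$K_0=\{(x,\omega):\ \langle\omega,e(t)\rangle<1+\mu\langle g(t),x\rangle\ \text{ for all }t\}.$$
The curve $\bigl(\gamma,(1+\mu\langle g,\gamma\rangle)e\bigr)$ is free, and its energy is
$$E(\gamma)+\tfrac12+\mu\int\langle g,\gamma\rangle+O(\mu^2).\tag{8.1}$$
Let $(y,\omega)$ be the minimizer with the same ends provided by Claim 8.1. Its first component is free for the original obstacles, so $E(y)\ge E(\gamma)$.

Put $\xi=\omega-e$; it vanishes at both ends. Integration by parts and Wirtinger's inequality give
$$\int|\dot\omega|^2=\int|\omega|^2+\int\bigl(|\dot\xi|^2-|\xi|^2\bigr)\ge\int|\omega|^2+\tfrac12\int|\dot\xi|^2.\tag{8.2}$$
Since $(y,\omega)$ avoids $K_0$, for each $s$ there is $t$ such that
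$$|\omega(s)|\ge\langle\omega(s),e(t)\rangle\ge1+\mu\langle g(t),y(s)\rangle .$$

In particular, $|\omega|\ge1-O(\mu)$. Comparing (8.1) with (8.2), we get $\int|\dot\xi|^2=O(\mu)$. Thus $\omega\to e$ uniformly as $\mu\to0$, and hence $t\to s$ modulo $2\pi$, uniformly in $s$. It follows that $|\omega|^2\ge1+2\mu\langle g,y\rangle-o(\mu)$. Comparing (8.1) with (8.2) once more, we get
$$E(y)-E(\gamma)+\mu\int\langle g,y-\gamma\rangle\le o(\mu).$$

Let $y_0$ be a partial limit of $y$ as $\mu\to0$. Then $\dot y_0$ has total variation at most $C(n+2,k+1,\Lambda)$. Moreover,
$$E(y_0)\le E(\gamma)\qquad\text{and}\qquad\int\langle G,\dot y_0-\dot\gamma\rangle=-\int\langle g,y_0-\gamma\rangle\ge0 .$$
Denote by $a$ the $L^2$ distance between $\dot y_0$ and $\dot\gamma$. By (2.2),
$$0\ge E(y_0)-E(\gamma)\ge\int\langle\nabla L(\dot\gamma),\dot y_0-\dot\gamma\rangle+\frac{a^2}{2\Lambda}\ge-\eta a+\frac{a^2}{2\Lambda}.$$
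So $a\le2\Lambda\eta$. Since $\eta$ is arbitrary, $\dot\gamma$ agrees almost everywhere with a function of total variation at most $C(n+2,k+1,\Lambda)$. As $|\dot\gamma|\ge\Lambda^{-1/2}$, the theorem follows from (2.1). ∎

*Proof of Corollary 1.2.* Let the hypersurface be the boundary of an open convex set $K$. Consider a shortest path outside $K$ with ends on $\partial K$. Any maximal arc of it outside $\overline K$ would be a straight segment with ends on $\partial K$, which is impossible by convexity. So this path runs in $\partial K$. Therefore every minimizing geodesic of $\partial K$ is a shortest path outside $K$, and the main theorem applies with $k=1$. ∎

*Proof of Corollary 1.3.* Denote the bodies by $F_i$. The forbidden positions form the $\binom N2$ open convex sets $\{x_i-x_j\in\operatorname{int}(F_j-F_i)\}$. In the coordinates $\sqrt{m_i}\,x_i$, the motion is a Euclidean shortest path that avoids them. ∎

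## 9. Final remarks

Local minimality is not enough in the main theorem: a helix on a round cylinder locally minimizes length outside that cylinder.

It is also essential that the path has to stay *outside* convex sets. Let $Z$ be any smooth simple arc on the unit sphere, and set
$$K=\{x:\langle x,z\rangle<1\text{ for all }z\in Z\}.$$
This set is open and convex, and the closed unit ball with $K$ removed is exactly $Z$. Thus one convex obstacle inside a round room can force arbitrarily large total curvature.

The induction in Section 7 gives no information on the size of the constant, and the connecting lemma relies on separating hyperplanes. This leaves two questions.

**9.1. Open question.** *For fixed $n$, does the optimal constant in the main theorem grow at most polynomially in $k$?*

**9.2. Open question.** *Does the main theorem hold for $k$ geodesically convex obstacles in a small ball of a Riemannian manifold?*
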